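\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, mathtools}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\e}{\mathbf{e}}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Noncommutative universal lattices]{Acylindrical hyperbolicity of noncommutative universal lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the elementary group $E_n(\Z\langle x_1,\dots,x_m\rangle)$ is acylindrically hyperbolic for all $n\geq 3$ and $m\geq 2$.
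Hence, unlike $\SL_n(\Z)$, it has superlinear divergence, unbounded quasimorphisms, and a nontrivial free normal subgroup.
The same argument gives a simple ring $R$ such that $E_n(R)$ is not simple modulo its center for any $n\geq 3$.
\end{abstract}

\maketitle

\section{Introduction}

For an associative ring $R$ with identity, the elementary group $E_n(R)$ is the subgroup of $\GL_n(R)$ generated by the elementary matrices.
When $n\geq3$, these groups tend to share the rigidity of the higher rank lattice $E_n(\Z)=\SL_n(\Z)$.
For example, Ershov and Jaikin-Zapirain proved that $E_n(R)$ has property (T) for every finitely generated ring $R$ \cite{EJ}.
Each such group is a quotient of $E_n(\Z\langle x_1,\dots,x_m\rangle)$ for some $m$, where $\Z\langle x_1,\dots,x_m\rangle$ is the free associative ring.
For this reason, the latter groups are called \emph{noncommutative universal lattices}.

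Several other forms of rigidity say that these groups have no negative curvature, and they are known under restrictions on the ring.
For $n\geq 3$, the group $\SL_n(\Z)$ has linear divergence \cite{DMS} and no unbounded quasimorphism \cite{BM}.
Mimura extended the second statement to Euclidean rings when $n\geq 6$ \cite{Mim10}.
He also proved that if $R$ is finitely generated and commutative and $n\geq3$, then every acylindrical action of $E_n(R)$ on a hyperbolic space has bounded orbits \cite{Mim18}.
The algebraic counterpart is the \emph{sandwich theorem}: for every normal subgroup $N$ of $E_n(R)$, there is an ideal $I$ such that $N$ contains the elementary matrices with off-diagonal entry in $I$ and is central modulo $I$.
It goes back to Bass \cite{Bass}, and it holds for $n\geq 3$ over commutative rings \cite{Wilson, Golubchik}, rings that are finitely generated modules over their centers \cite{Vas81}, and von Neumann regular rings \cite{Vas86}, among others.
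Gerasimov constructed rings for which $E_n(R)$ is not normal in $\GL_n(R)$ \cite{Ger}, but this phenomenon concerns matrices outside $E_n(R)$.
To our knowledge, it has remained open whether $E_n(R)$ itself has the above rigidity properties for all finitely generated rings, as it has property (T).

We show that all of these properties fail, however large $n$ is.

\begin{theorem}\label{thm:main}
Let $K$ be a commutative integral domain, and let $n\geq 3$ and $m\geq 2$.
Then $E_n(K\langle x_1,\dots,x_m\rangle)$ is acylindrically hyperbolic.
\end{theorem}

\begin{corollary}\label{cor:main}
Let $\Gamma=E_n(\Z\langle x_1,\dots,x_m\rangle)$ with $n\geq3$ and $m\geq2$.
\begin{enumerate}
\item Every asymptotic cone of $\Gamma$ has a cut point, and the divergence of $\Gamma$ is not linear.
\item The space of homogeneous quasimorphisms on $\Gamma$ is infinite-dimensional.
\item Every countable group embeds in a quotient of $\Gamma$.
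\item The group $\Gamma$ has a nontrivial free normal subgroup, and the sandwich theorem fails for this subgroup.
\end{enumerate}
\end{corollary}

For a simple ring $R$, the sandwich theorem would say that $E_n(R)$ is simple modulo its center, as it is for division rings.
Even this is false in general.

\begin{theorem}\label{thm:simple}
There is a countable simple ring $R$ without zero divisors such that, for every $n\geq3$, the quotient of $E_n(R)$ by its center is acylindrically hyperbolic.
In particular, this quotient is not simple.
\end{theorem}

Section \ref{sec:prelim} describes the rings that we use and collects the results that we quote.
In Section \ref{sec:proof}, we first apply the powers of one explicit matrix to a vector, and show that its degree decreases at the greatest possible rate up to a turning time and increases at that rate afterwards.
We then use the turning times to verify the projection axioms of Bestvina, Bromberg, and Fujiwara \cite{BBF}.
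Projecting to an axis by the time at which an object is shortest is an idea from Teichm\"uller space and Outer space; see Masur and Minsky \cite{MM} and especially Algom-Kfir \cite{AK}.
Degree arguments for $2\times 2$ matrices over free algebras are classical \cite{Cohn}, and Lamy and Przytycki proved acylindrical hyperbolicity for another group governed by degrees, the tame automorphism group of affine $3$-space \cite{LP}.
We do not determine the exact order of the divergence in Corollary \ref{cor:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Rings with a degree function}

All rings are associative with $1\neq0$.

\begin{definition}\label{def:adm}
A ring $R$ is \emph{admissible} if there are a function $\deg\colon R\to\Z_{\geq0}\cup\{-\infty\}$ and elements $x,y\in R$ such that the following hold for all $a,b\in R$:
\begin{enumerate}
\item[(D1)] $\deg a=-\infty$ if and only if $a=0$, and we have $\deg(a-b)\leq\max\{\deg a,\deg b\}$ and $\deg(ab)=\deg a+\deg b$;
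\item[(D2)] $\deg(xa+yb)=\deg(ax+by)=\max\{\deg a,\deg b\}+1$;
\item[(D3)] if $\deg a=\deg b=0$ and $ay^2=y^2b$, then $a=b$ and $a$ is central in $R$.
\end{enumerate}
\end{definition}

By (D1), units have degree $0$, and $\deg(a+b)=\deg a$ whenever $\deg b<\deg a$.
By (D2), the elements $x$ and $y$ have degree $1$.
For $k\geq1$, we put
\[
w_k\coloneqq yx^{2k-2}y,
\]
which has degree $2k$.
The next lemma is false over commutative rings, and it is the source of all the negative curvature in this paper.

\begin{lemma}\label{lem:code}
For elements $a_1,\dots,a_l$ of an admissible ring, we have
\[
\deg\Big(\sum_{k=1}^l w_ka_k\Big)=\deg\Big(\sum_{k=1}^l a_kw_k\Big)=\max_k\,(\deg a_k+2k).
\]
\end{lemma}

\begin{proof}
Put $S_{l+1}=0$ and $S_k=x(xS_{k+1})+ya_k$.
Then $\sum_k w_ka_k=yS_1$.
By (D2), we have $\deg S_k=\max\{\deg S_{k+1}+2,\ \deg a_k+1\}$.
Hence $\deg S_1=\max_k(\deg a_k+2k-1)$, which gives the formula for the first sum.
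For the second sum, reverse all products.
\end{proof}

We use two kinds of examples.

\begin{lemma}\label{lem:free}
If $K$ is a commutative integral domain and $m\geq2$, then $K\langle x_1,\dots,x_m\rangle$ is admissible.
\end{lemma}

\begin{proof}
Take the usual degree, $x=x_1$, and $y=x_2$.
Conditions (D1) and (D3) are clear.
Condition (D2) holds because $xa$ and $yb$ have no monomial in common, and neither do $ax$ and $by$.
\end{proof}

\begin{lemma}\label{lem:simple}
There is a countable admissible ring that is simple.
\end{lemma}

\begin{proof}
We use a ring of differential operators.
Let $F$ be the field of rational functions over $\Q$ in commuting variables $z_w$, where $w$ runs over the finite words in two letters $x,y$.
Let these letters act on $F$ as the derivations given by $x(z_w)=z_{xw}$ and $y(z_w)=z_{yw}$.
Let $R$ be the subring of $\mathrm{End}_{\Q}(F)$ generated by $x$, $y$, and the multiplications by elements of $F$.

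For $a\in F$, we have $xa=ax+x(a)$ and $ya=ay+y(a)$ in $R$.
Thus each element of $R$ is a finite sum $\sum_w a_ww$ with $a_w\in F$.
This expression is unique.
Indeed, if $w'$ is a sufficiently long word, then no variable $z_{ww'}$ occurs in the coefficients, so the value $\sum_w a_wz_{ww'}$ of the operator at $z_{w'}$ vanishes only if all $a_w$ do.
Define the degree to be the largest length of a word $w$ with $a_w\neq0$.
The commutation rules show that the parts of top degree multiply as in the free algebra $F\langle x,y\rangle$.
This gives (D1) and (D2).

For $b\in F$, we have $y^2b=by^2+2y(b)y+y(y(b))$.
Hence $ay^2=y^2b$ with $a,b\in F$ implies $a=b$ and $y(b)=0$.
Suppose that $b\notin\Q$, and let $w$ be a longest word with $\partial b/\partial z_w\neq0$.
Then $y(b)=\sum_{w'}(\partial b/\partial z_{w'})z_{yw'}$ is a polynomial of degree one in $z_{yw}$, so it is nonzero.
Therefore $b\in\Q$, and (D3) holds.

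Finally, let $r$ be a nonzero element of least degree in a nonzero ideal.
For $a\in F$, the element $ra-ar$ lies in the ideal and has smaller degree, so it is zero.
Hence $r$ is an $F$-linear operator on $F$, that is, the multiplication by a nonzero element of $F$.
Thus $r$ is a unit, and $R$ is simple.
\end{proof}

\subsection{Elementary groups and weighted degrees}

From now on, $R$ is an admissible ring and $n\geq3$.
Let $G=\GL_n(R)$, and let $Z\leq G$ be the group of scalar matrices whose entry is a central unit of $R$.
For $i\neq j$, let $e_{ij}(r)$ be the elementary matrix with entry $r$ in position $(i,j)$.
We have
\begin{equation}\label{eq:steinberg}
[e_{ij}(r),e_{jk}(r')]=e_{ik}(rr')\qquad (i,j,k\text{ distinct}).
\end{equation}
In particular, $E_n(R)$ is finitely generated if $R$ is.
A matrix of $G$ commutes with all elementary matrices if and only if it lies in $Z$, so the center of $E_n(R)$ is $E_n(R)\cap Z$.

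Let $M=R^n$ be the right $R$-module of columns.
We write $\e_1,\dots,\e_n$ for the standard columns and $\e_1^*,\dots,\e_n^*$ for the standard rows.
For a column $v$, a row $f$, and an $n\times n$ matrix $h$, define
\begin{gather*}
\nu(v)\coloneqq\max_j\,(\deg v_j+2j),\qquad
\nu^*(f)\coloneqq\max_j\,(\deg f_j-2j),\\
\|h\|\coloneqq\max_{k,j}\,(\deg h_{kj}+2k-2j).
\end{gather*}
An index $j$ is \emph{leading} for a nonzero column or row if it attains the corresponding maximum.
By (D1), we have
\[
\nu(hv)\leq\|h\|+\nu(v),\qquad \nu^*(fh)\leq\nu^*(f)+\|h\|,\qquad \|hh'\|\leq\|h\|+\|h'\|.
\]
We also have
\begin{equation}\label{eq:norm}
\|h\|=\max_j\,(\nu(h\e_j)-2j)=\max_k\,(\nu^*(\e_k^*h)+2k).
\end{equation}

For $a\in G$, let $[a]$ denote the function $v\mapsto\nu(a^{-1}v)$ on $M\setminus\{0\}$, and let $\X$ be the set of all these functions.
The group $G$ acts on functions by $(h\alpha)(v)=\alpha(h^{-1}v)$, so that $h[a]=[ha]$.
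The subgroup $Z$ acts trivially on $\X$.
Since $\nu(\e_j)=2j$, the formulas above give
\begin{equation}\label{eq:sup}
\|a^{-1}b\|=\max_{v\neq0}\,\big([a](v)-[b](v)\big).
\end{equation}
Every function in $\X$ has minimum $2$, so this number is nonnegative.
It follows that
\[
d([a],[b])\coloneqq\|a^{-1}b\|+\|b^{-1}a\|
\]
is a well-defined, integer-valued, $G$-invariant metric on $\X$.

\subsection{Acylindrically hyperbolic groups}

Suppose that a group $H$ acts by isometries on a geodesic Gromov hyperbolic space with base point $o$.
An element $g\in H$ is \emph{loxodromic} if $i\mapsto g^io$ is a quasi-isometric embedding of $\Z$.
It is a \emph{WPD element} if, for every $\varepsilon>0$, there is $N$ such that only finitely many elements of $H$ move both $o$ and $g^No$ by at most $\varepsilon$.
Neither condition depends on $o$.
The following characterization may serve as our definition.

\begin{theorem}[{\cite[Theorem 1.2]{Osin}}]\label{thm:osin}
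A group is acylindrically hyperbolic if and only if it is not virtually cyclic and acts on a hyperbolic space with a loxodromic WPD element.
\end{theorem}

We obtain the hyperbolic space from the next result.

\begin{theorem}[{\cite[Theorems A and B]{BBF}}]\label{thm:bbf}
Let $\Y$ be a collection of metric spaces isometric to $\mathbb{R}$.
Suppose that a nonempty subset $\pi_Y(W)\subset Y$ is given for all distinct $Y,W\in\Y$, and put $d_Y(U,W)=\diam(\pi_Y(U)\cup\pi_Y(W))$.
Assume that there is $\theta$ such that:
\begin{enumerate}
\item[(P0)] $\diam\pi_Y(W)\leq\theta$ for all distinct $Y,W$;
\item[(P1)] for distinct $U,W,Y$, at most one of $d_Y(U,W)$, $d_W(U,Y)$, and $d_U(W,Y)$ exceeds $\theta$;
\item[(P2)] for all $U,W$, only finitely many $Y\neq U,W$ satisfy $d_Y(U,W)>\theta$.
\end{enumerate}
Then there is a geodesic space $\mathcal{C}$, quasi-isometric to a tree, which contains disjoint isometrically embedded copies of the members of $\Y$, such that the nearest point projection of any member to any other has uniformly bounded diameter.
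If a group acts isometrically on the disjoint union of the members of $\Y$ and the sets $\pi_Y(W)$ are equivariant, then the action extends to an isometric action on $\mathcal{C}$.
\end{theorem}

Finally, we list the consequences of acylindrical hyperbolicity that we need.

\begin{theorem}\label{thm:consequences}
Let $H$ be an acylindrically hyperbolic group.
\begin{enumerate}
\item If $H$ is finitely generated, then all its asymptotic cones have cut points \cite{Sisto}, and so its divergence is not linear \cite{DMS}.
\item The space of homogeneous quasimorphisms on $H$ is infinite-dimensional \cite{BF, HO}.
\item Every countable group embeds in a quotient of $H$, and $H$ has a nontrivial free normal subgroup \cite{DGO}.
\end{enumerate}
\end{theorem}

\section{Proof of the main results}\label{sec:proof}

\subsection{Degrees along the powers of one matrix}

Let $u$ be the upper triangular matrix with $1$ on the diagonal and $u_{kj}=w_{j-k}$ for $k<j$.
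Let $J$ be the permutation matrix with $J\e_j=\e_{n+1-j}$.
We put
\[
g\coloneqq uJ,\qquad c\coloneqq 2n-2.
\]
For instance, if $n=3$, then
\[
g=\begin{pmatrix} yx^2y & y^2 & 1\\ y^2 & 1 & 0\\ 1 & 0 & 0\end{pmatrix}.
\]
The matrix $g^2=u(JuJ)$ is a product of two unitriangular matrices, so it lies in $E_n(R)$.
We have $\|u\|=\|1-u\|=0$ and $u^{-1}=\sum_{k=0}^{n-1}(1-u)^k$, so $\|u^{-1}\|\leq0$.
Therefore $\nu(uv)=\nu(v)$ and $\nu^*(fu)=\nu^*(f)$ for all $v$ and $f$.

For $i\in\Z$, a nonzero column $v$, and a nonzero row $f$, put
\[
\nu_i(v)\coloneqq\nu(g^{-i}v),\qquad \nu_i^*(f)\coloneqq\nu^*(fg^i).
\]
Thus $\nu_i=[g^i]\in\X$.
We define the \emph{slopes}
\[
s_i(v)\coloneqq\nu_i(v)-\nu_{i-1}(v),\qquad s_i(f)\coloneqq\nu^*_i(f)-\nu^*_{i-1}(f).
\]
Since $s_{i+k}(v)=s_k(g^{-i}v)$ and $s_{i+k}(f)=s_k(fg^i)$, statements about slopes can be moved to $i=0$.

\begin{lemma}\label{lem:slope}
All slopes lie in $[-c,c]$.
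Moreover, the following hold:
\begin{enumerate}
\item $s_0(v)=-c$ if and only if $1$ is leading for $v$, and $s_1(v)=c$ if and only if $1$ is leading for $u^{-1}v$.
If $s_0(v)=c$, then $n$ is the only leading index for $v$.
\item $s_0(f)=-c$ if and only if $n$ is leading for $f$, and $s_1(f)=c$ if and only if $n$ is leading for $fu$.
If $s_0(f)=c$, then $1$ is the only leading index for $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $u$ preserves $\nu$ and $\nu^*$, we have
\begin{align*}
s_0(v)&=\nu(v)-\nu(Jv), & s_1(v)&=\nu(Ju^{-1}v)-\nu(u^{-1}v),\\
s_0(f)&=\nu^*(f)-\nu^*(fJ), & s_1(f)&=\nu^*(fuJ)-\nu^*(fu).
\end{align*}
Put $\eta_j=2(n+1-2j)$, so that $c=\eta_1>\dots>\eta_n=-c$.
Then
\[
\nu(Jv)=\max_j\,(\deg v_j+2j+\eta_j),\qquad \nu^*(fJ)=\max_j\,(\deg f_j-2j-\eta_j).
\]
Hence $\nu(Jv)\leq\nu(v)+c$, with equality exactly when $1$ is leading for $v$.
Also $\nu(Jv)\geq\nu(v)+\eta_j$ for each leading index $j$, and the right-hand side exceeds $\nu(v)-c$ unless $j=n$.
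This proves the claims for columns.
The claims for rows follow in the same way from the formula for $\nu^*(fJ)$.
\end{proof}

\begin{lemma}\label{lem:turn}
Let $z$ be a nonzero column or row.
For every $i$, we have
\begin{equation}\label{eq:dichotomy}
s_i(z)=-c\quad\text{or}\quad s_{i+1}(z)=c.
\end{equation}
There is a least integer $\tau(z)$ with $s_{\tau(z)}(z)\neq-c$, and
\[
s_i(z)=-c\ \text{ for } i<\tau(z),\qquad s_i(z)=c\ \text{ for } i>\tau(z).
\]
\end{lemma}

\begin{proof}
It suffices to prove \eqref{eq:dichotomy} for $i=0$.
Let $v$ be a nonzero column with $s_1(v)\neq c$.
Then $1$ is not leading for $v'=u^{-1}v$.
We have
\[
v_1=v'_1+\sum_{j=2}^n w_{j-1}v'_j .
\]
By Lemma \ref{lem:code}, the sum over $j$ has degree $\max_{j\geq2}(\deg v'_j+2j)-2=\nu(v')-2$, which is larger than $\deg v'_1$.
Hence $\deg v_1+2=\nu(v')=\nu(v)$.
So $1$ is leading for $v$, and $s_0(v)=-c$.

Let $f$ be a nonzero row with $s_0(f)\neq-c$.
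Then $n$ is not leading for $f$.
We have
\[
(fu)_n=f_n+\sum_{j=1}^{n-1}f_jw_{n-j}.
\]
By Lemma \ref{lem:code}, the sum over $j$ has degree $\max_{j<n}(\deg f_j-2j)+2n=\nu^*(f)+2n$, which is larger than $\deg f_n$.
So $n$ is leading for $fu$, and $s_1(f)=c$.
This proves \eqref{eq:dichotomy}.

By \eqref{eq:dichotomy}, once a slope differs from $-c$, all later slopes equal $c$.
The numbers $\nu_i(v)$ and $\nu_i^*(f)$ are at least $-2n$ for all $i\in\Z$.
Hence the slopes of $z$ are neither all equal to $-c$ nor all equal to $c$, and the last assertion follows.
\end{proof}

We call $\tau(z)$ the \emph{turning time} of $z$.

\begin{lemma}\label{lem:pairing}
Let $f$ be a nonzero row and $v$ a nonzero column.
If $\{s_i(f),s_i(v)\}=\{c,-c\}$, then
\[
\deg(fv)=\nu_i^*(f)+\nu_i(v)=\nu_{i-1}^*(f)+\nu_{i-1}(v).
\]
In particular, $fv=0$ implies $|\tau(f)-\tau(v)|\leq1$.
\end{lemma}

\begin{proof}
The second equality holds because the slopes are opposite.
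For the first, we may assume $i=0$, since $fv=(fg^i)(g^{-i}v)$.
We have $\deg(f_jv_j)\leq\nu^*(f)+\nu(v)$, with equality exactly when $j$ is leading for both $f$ and $v$.
By Lemma \ref{lem:slope}, there is exactly one such $j$: it is $n$ if $s_0(v)=c$, and it is $1$ if $s_0(f)=c$.
Hence $\deg(fv)=\nu^*(f)+\nu(v)$.

If $|\tau(f)-\tau(v)|\geq2$, then the hypothesis holds for an integer $i$ strictly between the two turning times, and so $fv\neq0$.
\end{proof}

The next lemma is where we use $n\geq3$.

\begin{lemma}\label{lem:basis}
For $a\in G$, put $\tau(a)\coloneqq\tau(a\e_1)$.
If $z$ is a column of $a$ or a row of $a^{-1}$, then $|\tau(z)-\tau(a)|\leq3$.
\end{lemma}

\begin{proof}
For $k\neq j$, the product of the $k$-th row of $a^{-1}$ and the $j$-th column of $a$ is zero.
By Lemma \ref{lem:pairing}, their turning times differ by at most $1$.
Thus the rows with $k\neq1$ have turning times within $1$ of $\tau(a)$.
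For each $j$, we can choose $k\notin\{1,j\}$, so every column has turning time within $2$ of $\tau(a)$.
Comparing the first row with the second column gives the remaining case.
\end{proof}

We now describe the position of the points of $\X$ relative to the \emph{axis}
\[
A\coloneqq\{\nu_i\mid i\in\Z\}\subset\X.
\]

\begin{lemma}\label{lem:axis}
\begin{enumerate}
\item We have $d(\nu_i,\nu_j)=2c|i-j|$ for all $i,j$.
\item If $\nu_p$ is a point of $A$ nearest to $[a]$, then $|p-\tau(a)|\leq4$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $s_0(\e_n)=c$ and $s_0(\e_1)=-c$.
By \eqref{eq:dichotomy}, we get $s_k(\e_n)=c$ for $k\geq0$ and $s_k(\e_1)=-c$ for $k\leq0$.
Since all slopes lie in $[-c,c]$, the maximum of $\nu_k-\nu_0$ equals $c|k|$ for every $k\in\Z$.
Part (1) follows from \eqref{eq:sup} and $G$-invariance.

By \eqref{eq:norm}, we have
\begin{equation}\label{eq:toaxis}
\|g^{-i}a\|=\max_j\,(\nu_i(a\e_j)-2j),\qquad
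\|a^{-1}g^i\|=\max_k\,(\nu_i^*(\e_k^*a^{-1})+2k).
\end{equation}
By Lemmas \ref{lem:turn} and \ref{lem:basis}, the difference $d([a],\nu_i)-d([a],\nu_{i-1})$ therefore equals $2c$ for $i\geq\tau(a)+4$ and $-2c$ for $i\leq\tau(a)-4$.
This gives part (2).
\end{proof}

\begin{lemma}\label{lem:between}
Let $\nu_p$ and $\nu_q$ be points of $A$ nearest to $\alpha\in\X$ and $\beta\in\X$, respectively.
Suppose that $p+9\leq i\leq q-9$.
Then the following hold:
\begin{enumerate}
\item $d(\alpha,\beta)=d(\alpha,\nu_i)+d(\nu_i,\beta)$.
\item There are integers $s,t$ such that $\nu_i=\max\{\alpha+s,\ \beta+t\}$ as functions on $M\setminus\{0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\alpha=[a]$ and $\beta=[b]$.
By Lemma \ref{lem:axis}, we have $i\geq\tau(a)+5$ and $i+1\leq\tau(b)-4$.
By Lemma \ref{lem:basis}, both $s_i$ and $s_{i+1}$ equal $c$ on the columns of $a$ and the rows of $a^{-1}$, and both equal $-c$ on the columns of $b$ and the rows of $b^{-1}$.
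Hence Lemma \ref{lem:pairing} gives
\[
\deg\,(a^{-1}b)_{kj}=\nu_i^*(\e_k^*a^{-1})+\nu_i(b\e_j)
\]
for all $k$ and $j$.
Adding $2k-2j$, taking the maximum, and using \eqref{eq:toaxis}, we obtain $\|a^{-1}b\|=\|a^{-1}g^i\|+\|g^{-i}b\|$.
The same argument applies to $b^{-1}a$.
The sum of the two equalities is part (1).

For part (2), put $s=-\|a^{-1}g^i\|$ and $t=-\|b^{-1}g^i\|$.
By \eqref{eq:sup}, both $\alpha+s$ and $\beta+t$ are at most $\nu_i$.
Let $v\neq0$.
If $s_i(v)=-c$, then Lemma \ref{lem:pairing} and \eqref{eq:toaxis} give
\[
\alpha(v)=\max_k\,\big(\deg(\e_k^*a^{-1}v)+2k\big)=\|a^{-1}g^i\|+\nu_i(v),
\]
that is, $\alpha(v)+s=\nu_i(v)$.
Otherwise $s_{i+1}(v)=c$ by \eqref{eq:dichotomy}.
Applying Lemma \ref{lem:pairing} with the index $i+1$ to $v$ and the rows of $b^{-1}$, we get $\beta(v)+t=\nu_i(v)$ in the same way.
\end{proof}

\subsection{Construction of the action}

The results of the introduction will be deduced from the following proposition, whose proof occupies this subsection.

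\begin{proposition}\label{prop:wpd}
Let $R$ be an admissible ring and $n\geq3$.
Then $G/Z$ acts on a hyperbolic space so that the image of $g^2$ is a loxodromic WPD element.
\end{proposition}

We call the subsets $hA$ of $\X$, for $h\in G$, \emph{lines}.
For distinct lines $Y$ and $W$, let $\pi_Y(W)$ be the set of all points of $Y$ that are nearest in $Y$ to some point of $W$.
These sets are nonempty because $d$ is integer-valued, and they are $G$-equivariant.
We define $d_Y(U,W)$ as in Theorem \ref{thm:bbf}.
To bound the projections, we need two rigidity statements about $A$.

\begin{lemma}\label{lem:recognize}
If $\mu\in\X$ and $\mu=\max\{\nu_k+s,\ \nu_l+t\}$ for some integers $k,l,s,t$, then $\mu\in A$.
\end{lemma}

\begin{proof}
For a nonzero column $v$ with turning time $\tau$, put
\[
P(v)\coloneqq\nu_{\tau-1}(v)+c(\tau-1),\qquad Q(v)\coloneqq\nu_\tau(v)-c\tau.
\]
By Lemma \ref{lem:turn}, we have $\nu_i(v)=P(v)-ci$ for $i<\tau$ and $\nu_i(v)=Q(v)+ci$ for $i\geq\tau$.
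Since all slopes lie in $[-c,c]$, it follows that
\begin{equation}\label{eq:PQ}
\nu_i=\max\{P-ci,\ Q+ci\}\qquad(i\in\Z).
\end{equation}
Hence, up to an additive constant, $\mu$ equals $\max\{P-r,\ Q+r\}$ for some real number $r$.
Write $r=ci-\lambda$ with $i\in\Z$ and $0\leq\lambda<c$.
By \eqref{eq:PQ}, we have
\[
\max\{P-r,\ Q+r\}=\max\{\nu_{i-1}-c+\lambda,\ \nu_i-\lambda\}.
\]
Thus $g^{-i}\mu\in\X$ differs by a constant from $\mu'\coloneqq\max\{\nu_{-1}-c+\lambda,\ \nu_0-\lambda\}$.
Since $\nu_{-1}(v)=\nu(Jv)$, we have $\mu'(v)=\max_j(\deg v_j+\kappa_j)$, where
\[
\kappa_j=\max\{4-2j+\lambda,\ 2j-\lambda\}=2+|2j-2-\lambda|.
\]

Suppose that $\lambda>0$.
Then $2\leq\kappa_j<2+c$ for every $j$.
So the vectors $v$ with $\mu'(v)<\min\mu'+c$ include $\e_1,\dots,\e_n$, and they generate the module $M$.
This generation property of a function is preserved by adding constants and by the action of $G$, so $\nu$ must have it too.
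However, $\nu(v)<2+c=2n$ forces $v_n=0$, which is a contradiction.

Therefore $\lambda=0$ and $\mu'=\nu$.
So $\mu-\nu_i$ is constant, and the constant is zero because both functions have minimum $2$.
\end{proof}

\begin{lemma}\label{lem:fix}
If $h\in G$ fixes three consecutive points of $A$, then $h\in Z$.
\end{lemma}

\begin{proof}
After conjugating by a power of $g$, we may assume that $h$ fixes $\nu_{-1}=[J]$, $\nu_0=[1]=[u]$, and $\nu_1=[uJ]$.
A matrix that fixes $\nu_0$ satisfies $\|h\|=0$, so it is upper triangular with diagonal entries of degree at most $0$.
The same applies to $JhJ$.
Hence $h$ is diagonal, with entries $h_1,\dots,h_n$ of degree $0$.

The matrix $h'=u^{-1}hu$ also fixes $[1]$ and $[J]$, so it is diagonal too.
The diagonal entries of the equation $hu=uh'$ give $h'=h$, and the entries in positions $(k,k+1)$ then give $h_ky^2=y^2h_{k+1}$.
By (D3), all $h_k$ are equal and central.
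\end{proof}

\begin{lemma}\label{lem:P0}
For distinct lines $Y$ and $W$, we have $\diam\pi_Y(W)\leq40c$.
\end{lemma}

\begin{proof}
We may assume that $Y=A$ and $W=hA$.
If the bound fails, then there are $\alpha,\beta\in W$ with nearest points $\nu_p,\nu_q\in A$ such that $q-p\geq21$.
Let $p+9\leq i\leq p+12$.
By Lemma \ref{lem:between}, there are integers $s,t$ with
\[
h^{-1}\nu_i=\max\{h^{-1}\alpha+s,\ h^{-1}\beta+t\}.
\]
Since $h^{-1}\alpha$ and $h^{-1}\beta$ lie in $A$, Lemma \ref{lem:recognize} shows that $\nu_i\in W$.

Thus $W$ contains four consecutive points of $A$.
By Lemma \ref{lem:axis}, they are also consecutive in $W$.
Hence one of the elements $hg^{\pm1}h^{-1}$, say $g'$, maps each of the first three points to the next one.
By Lemma \ref{lem:fix}, we have $g^{-1}g'\in Z$, so $g$ and $g'$ act on $\X$ in the same way.
Therefore $W=\langle g'\rangle\nu_{p+9}=\langle g\rangle\nu_{p+9}=A$, which is a contradiction.
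\end{proof}

Put $\theta_1\coloneqq116c$.

\begin{lemma}\label{lem:order}
Let $Y$ be a line distinct from the lines $U$ and $W$, and suppose that $d_Y(U,W)>\theta_1$.
Then $d(\alpha,Y)<d(\alpha,W)$ for every $\alpha\in U$.
\end{lemma}

\begin{proof}
We may assume that $Y=A$.
Let $\beta$ be a point of $W$ nearest to $\alpha$, and let $\nu_p,\nu_q$ be points of $A$ nearest to $\alpha,\beta$, respectively.
By Lemma \ref{lem:P0}, we have $d(\nu_p,\nu_q)>\theta_1-80c=36c$, so $|p-q|>18$.
Let $i$ be the integer between $p$ and $q$ with $|i-p|=9$.
Lemma \ref{lem:between}, with $\alpha$ and $\beta$ exchanged if $q<p$, gives $d(\alpha,\beta)\geq d(\alpha,\nu_i)$.
By Lemma \ref{lem:axis}, the indices of two points of $A$ nearest to $\alpha$ differ by at most $8$.
Hence $d(\alpha,\nu_i)>d(\alpha,A)$.
\end{proof}

\begin{lemma}\label{lem:axioms}
The lines satisfy \textup{(P0)}, \textup{(P1)}, and \textup{(P2)} with $\theta=2\theta_1$.
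\end{lemma}

\begin{proof}
Axiom (P0) follows from Lemma \ref{lem:P0}.
If $U,W,Y$ are distinct and both $d_Y(U,W)$ and $d_W(U,Y)$ exceed $\theta_1$, then Lemma \ref{lem:order} gives $d(\alpha,Y)<d(\alpha,W)<d(\alpha,Y)$ for $\alpha\in U$.
This is impossible, so (P1) holds even with the constant $\theta_1$.

For (P2), fix lines $U,W$ and a point $\alpha\in U$.
Let $\mathcal{S}$ be the set of lines $Y\neq U,W$ with $d_Y(U,W)>2\theta_1$.
By Lemma \ref{lem:order}, the function $Y\mapsto d(\alpha,Y)$ maps $\mathcal{S}$ into the finite set of integers in $[0,d(\alpha,W)]$.
It remains to show that it is injective.

Let $Y,Y'\in\mathcal{S}$ be distinct.
If $d_Y(U,Y')>\theta_1$, then $d(\alpha,Y)<d(\alpha,Y')$ by Lemma \ref{lem:order}.
Otherwise, the triangle inequality for $d_Y$ gives $d_Y(Y',W)>\theta_1$.
Then $d_{Y'}(Y,W)\leq\theta_1$ by the first paragraph, and hence $d_{Y'}(U,Y)>\theta_1$.
In this case $d(\alpha,Y')<d(\alpha,Y)$.
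\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:wpd}]
By Lemma \ref{lem:axis}, each line $Y$ is isometric to $2c\Z$.
Join its consecutive points by intervals of length $2c$ to get a copy $\widehat{Y}$ of $\mathbb{R}$.
The group $G/Z$ acts isometrically on the disjoint union of these copies.
By Lemma \ref{lem:axioms} and Theorem \ref{thm:bbf}, this action extends to a hyperbolic space $\mathcal{C}$.
The element $g$ translates the isometrically embedded line $\widehat{A}$ by $2c$, so $g^2$ is loxodromic.

Let $B$ bound the diameters of the nearest point projections between distinct lines in $\mathcal{C}$.
Given $\varepsilon>0$, choose $N$ with $4cN>B+4\varepsilon$.
Suppose that $h\in G/Z$ moves both $\nu_0$ and $\nu_{2N}$ by at most $\varepsilon$ in $\mathcal{C}$.
Then the projection of $h\widehat{A}$ to $\widehat{A}$ contains a point within $2\varepsilon$ of $\nu_0$ and a point within $2\varepsilon$ of $\nu_{2N}$.
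Its diameter exceeds $B$, so $hA=A$.
By Lemma \ref{lem:fix}, the element $h$ is determined by the isometry that it induces on $A$.
Only finitely many isometries of $2c\Z$ move $0$ by at most $\varepsilon$.
Hence $g^2$ is a WPD element.
\end{proof}

\subsection{Deduction of the theorems}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:simple}]
Let $R$ be admissible, and put $\overline{E}=E_n(R)/(E_n(R)\cap Z)$.
This subgroup of $G/Z$ contains the image of $g^2$, so it has a loxodromic WPD element by Proposition \ref{prop:wpd}.
It also contains a copy $e_{12}(R)$ of the additive group of $R$.
The latter is not finitely generated, because the degree is unbounded on $R$.
Hence $\overline{E}$ is not virtually cyclic, and it is acylindrically hyperbolic by Theorem \ref{thm:osin}.

Take $R$ as in Lemma \ref{lem:simple}.
It has no zero divisors by (D1), and $\overline{E}$ is not simple by Theorem \ref{thm:consequences}.
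This proves Theorem \ref{thm:simple}.

Now take $R=K\langle x_1,\dots,x_m\rangle$, which is admissible by Lemma \ref{lem:free}.
An element of $E_n(R)\cap Z$ is a scalar $\lambda\in K$.
Setting all $x_i$ equal to $0$ and taking the determinant, we get $\lambda^n=1$.
So $E_n(R)\cap Z$ is finite, and $g^2$ is a loxodromic WPD element for the action of $E_n(R)$ itself.
Theorem \ref{thm:main} follows from Theorem \ref{thm:osin}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The group $\Gamma$ is finitely generated.
Theorems \ref{thm:main} and \ref{thm:consequences} give parts (1), (2), and (3), as well as a nontrivial free normal subgroup $N$.

Suppose that $e_{ij}(r)\in N$ for some $r\neq0$, and choose $k\neq i,j$.
By \eqref{eq:steinberg}, the subgroup $N$ contains $e_{ik}(rx_1^l)$ for every $l\geq0$.
These matrices generate an abelian group that is not cyclic, which is impossible in a free group.
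So the ideal in the sandwich theorem would have to be zero, and $N$ would be central.
But $N$ is infinite, while the center of $\Gamma$ is finite.
\end{proof}

\end{document}
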